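\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cross}{cr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\linsp}{span}

\title{Optimal diameter bounds for curved and totally unimodular polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dadush and H\"ahnle proved that an $n$-dimensional polyhedron has diameter at most
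$\frac{8n}{\tau}(1+\ln\frac1\tau)$ if every vertex normal cone contains a ball of
radius $\tau$ around a unit vector. Their theorem underlies the best known bounds
in terms of the subdeterminants of the constraint matrix, including $O(n^3\ln n)$
in the totally unimodular case.

We prove the bound $8n/\tau$, with no logarithm and with an arbitrary convex body
in place of the ball. The proof uses the Brunn--Minkowski inequality to find, near
every vertex, a union of normal cones with a small boundary. It then joins two
such unions by a random path.

It follows that totally unimodular polyhedra have diameter at most $8n^2$, which
is optimal up to the constant. More generally, the diameter is at most
$8n^2\Delta$ for integral matrices with $n\times n$ minors bounded by $\Delta$,
and at most $8n^2/\delta$ under the local $\delta$-distance property. We show that
the orders $n/\tau$ and $n^2/\delta$ are attained in the Euclidean setting for
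$\tau=O(1/n)$ and $\delta=O(1/\log n)$. We also give a shadow simplex path of
expected length $O(n^2\Delta\ln(2n\Delta))$ between any two vertices.
\end{abstract}

\section{Introduction}

A simplex algorithm optimizes a linear function over a polyhedron $P$ by walking
in the graph formed by its vertices and bounded edges. The diameter of this graph
therefore limits what any pivot rule can achieve. For general polyhedra, the known
upper bounds are quasi-polynomial, following Kalai and Kleitman~\cite{KK}.
Santos~\cite{San} refuted the Hirsch conjecture, and a counterexample to its
polynomial version has recently been reported (see the account in~\cite{CW}).
Polynomial bounds are known when the constraints are well conditioned, and there
one can ask for the exact order of growth.

\begin{question}\label{q:main}
How large can the diameter of an $n$-dimensional polyhedron with a totally
unimodular constraint matrix be? More generally, how does the diameter depend on
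$n$ and on the conditioning of the constraints?
\end{question}

Balinski's work on dual transportation polyhedra~\cite{Bal} gives a lower bound of
$\Omega(n^2)$ in the totally unimodular case. The first polynomial upper bound is
due to Dyer and Frieze~\cite{DF}. Bonifas et al.~\cite{BDEHN} obtained
$O(n^4\Delta^2\ln(n\Delta))$ for integral matrices with all subdeterminants at
most $\Delta$, by an expansion argument in the normal fan. Brunsch and
R\"oglin~\cite{BR} and Eisenbrand and Vempala~\cite{EV} gave algorithmic versions
in terms of a geometric parameter $\delta$.

Dadush and H\"ahnle~\cite{DH} improved these results. They call a polyhedron
\emph{$\tau$-wide} if each vertex normal cone contains a Euclidean ball of radius
$\tau$ centered at a unit vector, and they bound the diameter of such a polyhedron
by $\frac{8n}{\tau}(1+\ln\frac1\tau)$. This yields
$O(\frac{n^2}{\delta}\ln\frac n\delta)$ in terms of $\delta$, and $O(n^3\ln n)$
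for totally unimodular matrices.

Later bounds have been derived from their theorem. Bludov et al.~\cite{BGK}
combined it with a change of coordinates to get $O(n^3\Delta\ln(n\Delta))$, where
$\Delta$ need only bound the $n\times n$ minors. Ekbatani, Natura and
V\'egh~\cite{ENV} translated it into a bound in terms of circuit imbalances. By a
different, spectral method, Narayanan, Shah and Srivastava~\cite{NSS} proved a
bound for polytopes that is nearly quadratic in $n$ but also depends on the size of
the right-hand side. To our knowledge, $O(n^3\ln n)$ has remained the best bound
for totally unimodular polyhedra. Even for dual network flow polyhedra, the bound
of Borgwardt, Finhold and Hemmecke~\cite{BFH} is cubic in the number of nodes when
the network is dense.

\section{Results}\label{sec:results}

We show that the answer to the first part of Question~\ref{q:main} is
$\Theta(n^2)$. This follows from a strengthening of the theorem of~\cite{DH} in
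two respects: the logarithm is removed, and width may be measured by any convex
body.

Throughout, $P=\{x\in\R^n:Ax\le b\}$ is nonempty and $A$ has rank $n$ and rows
$a_1,\dots,a_m$. We do not assume that $P$ is bounded or simple. The normal cone
$N_v$ of a vertex $v$ is generated by the rows that are tight at $v$. These cones
cover $\Sigma=\cone(a_1,\dots,a_m)$.

\begin{definition}[Width relative to a body]\label{def:wide}
Let $Q$ be a compact convex set with nonempty interior such that
$0\in Q\subseteq\Sigma$, and let $\tau\in(0,1]$. We call $P$
\emph{$(Q,\tau)$-wide} if for every vertex $v$ there is a point $u_v\in Q$ with
\[
  u_v+\tau Q\subseteq N_v .
\]
\end{definition}

A $\tau$-wide polyhedron is $(Q,\tau)$-wide for the intersection $Q$ of $\Sigma$
with the Euclidean unit ball.

\begin{theorem}[Diameter Bound, see Theorem~\ref{thm:diam}]\label{thm:main}
Every $(Q,\tau)$-wide polyhedron in $\R^n$ has diameter at most $8n/\tau$. In
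particular, this holds for every $\tau$-wide polyhedron.
\end{theorem}

For totally unimodular matrices, the Euclidean estimate of~\cite{DH} is
$\tau\ge1/n^2$. A body built from the rows of $A$ gives $\tau=1/n$. To state this
in general, recall that a \emph{feasible basis} at a vertex is a set $B$ of $n$
linearly independent rows that are tight there. The $j$-th row of $AA_B^{-1}$
lists the coordinates of $a_j$ in this basis.

\begin{definition}[Tableau bound]
We say that $P$ has \emph{tableau bound} $\kappa\ge1$ if every vertex has a
feasible basis $B$ for which all entries of $AA_B^{-1}$ lie in $[-\kappa,\kappa]$.
\end{definition}

\begin{lemma}\label{lem:tableau}
If $P$ has tableau bound $\kappa$, then it is $(Q,\frac1{n\kappa})$-wide for
$Q=\conv(0,a_1,\dots,a_m)$.
\end{lemma}
\begin{proof}
Let $B$ be such a basis at $v$, and put $u_v=\frac1n\sum_{i\in B}a_i\in Q$. In the
basis $B$, every coordinate of $u_v$ equals $1/n$, and every coordinate of a point
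$y\in Q$ is at least $-\kappa$. Hence $u_v+y/(n\kappa)$ has nonnegative
coordinates, and so it lies in $N_v$.
\end{proof}

The tableau bound is controlled by each of the usual condition measures. The
\emph{local $\delta$-distance property}~\cite{BR,DH} requires that, in every
feasible basis, each row $a_i$ has distance at least $\delta\|a_i\|$ from the span
of the other rows. The \emph{circuit imbalance} $\kappa_M$ of a matrix
$M$~\cite{ENV} is the largest ratio $|g_i/g_j|$ between nonzero entries of a
support-minimal nonzero vector $g\in\ker M$.

\begin{corollary}[see Appendix~\ref{sec:additional}]\label{cor:main}
A polyhedron with tableau bound $\kappa$ has diameter at most $8n^2\kappa$. In
particular, the diameter is at most
\begin{enumerate}
\item $8n^2$, if $A$ is totally unimodular;
\item $8n^2\Delta$, if $A$ is integral and its $n\times n$ minors are at most
      $\Delta$ in absolute value;
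\item $8n^2/\delta$, if $P$ has the local $\delta$-distance property;
\item $8\min\{r,m-r\}^2\kappa_M$, for a polyhedron $\{x\in\R^m:Mx=h,\ x\ge0\}$ in
      standard form with $M\in\R^{r\times m}$ of rank $r$.
\end{enumerate}
\end{corollary}

The first two bounds improve on~\cite{DH} and~\cite{BGK} by factors of order
$n\ln n$ and $n\ln(n\Delta)$. The third removes the logarithm from~\cite{DH}. The
fourth improves the bound $O((m-r)^3r\kappa_M\ln(\kappa_M+m))$ of~\cite{ENV}, and
it is independent of the number of variables once $m\ge2r$. The next theorem shows
how far these estimates are sharp.

\begin{theorem}[Lower Bounds, see Section~\ref{sec:lower}]\label{thm:lower}
Let $n\ge3$ and $\mu=\lfloor(n-1)^2/4\rfloor$. There are simple $n$-dimensional
polyhedra of each of the following kinds.
\begin{enumerate}
\item For every $\tau\in(0,1]$: $(Q,\tau)$-wide for some $Q$, with diameter at
      least $\lfloor n/2\rfloor\lfloor1/\tau\rfloor$.
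\item For every $\tau\le1/(54n)$: $\tau$-wide, with diameter at least
      $(n-2)/(108\tau)$.
\item Totally unimodular, with diameter at least $\mu$.
\item For every $\kappa\ge1$: with tableau bound $\kappa$ and diameter at least
      $\mu\kappa/3$.
\item For every $\delta\le1/(17\lceil\log_2n\rceil)$: with the local
      $\delta$-distance property and diameter at least $\mu/(34\delta)$.
\item For every integer $\Delta\ge1$: with an integral matrix whose $n\times n$
      minors are at most $\Delta$ in absolute value, and diameter at least
      $(n-2)\Delta$.
\end{enumerate}
\end{theorem}

Item~3 is Balinski's bound, which we recover as a special case. Thus the bounds
$8n/\tau$ for general bodies and $8n^2\kappa$ have the optimal order for all values
of the parameters. Two gaps remain. For the Euclidean ball we do not determine the
optimal order when $\tau$ or $\delta$ lies above the stated ranges. For
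subdeterminants, the joint dependence on $n$ and $\Delta$ lies between
$n^2+n\Delta$ and $n^2\Delta$. We also note that the examples in items~2--6 are
unbounded.

The proof of Theorem~\ref{thm:main} does not give an efficient way to find the
path. At the cost of a logarithm, it can be replaced by an explicit one.

\begin{theorem}[Shadow Simplex Path, see Section~\ref{sec:shadow}]\label{thm:shadow}
Let $P$ be $(Q,\tau)$-wide, let $v,w$ be vertices, and let $X$ be uniform on $Q$.
The shadow simplex path along the segments $[u_v,X]$ and $[X,u_w]$ joins $v$ to $w$
and has expected length at most $\frac{2n}{\tau}(1+\ln\frac1\tau)$.
\end{theorem}

With tableau bound $\kappa$ this is $2n^2\kappa(1+\ln(n\kappa))$. For totally
unimodular matrices it improves the constructive bound of~\cite{DH} from
$O(n^3\ln n)$ to $O(n^2\ln n)$.

\paragraph{Random paths between large sets.}
As an objective moves along a segment $[c,d]\subseteq\Sigma$ in general position,
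its optimal vertex moves along a path in the graph of $P$. This is the
\emph{shadow simplex path}, and we write $\cross[c,d]$ for its length. For a
compact set $U$, define its perimeter relative to $Q$ by
\[
  \per(U)=\limsup_{\eps\downarrow0}\frac{\vol(U+\eps Q)-\vol(U)}{\eps}.
\]
Our first tool bounds the length of random shadow simplex paths.

\begin{theorem}[Intersection bounds, see Section~\ref{sec:intersection}]\label{thm:cross}
Let $P$ be $(Q,\tau)$-wide.
\begin{enumerate}
\item Let $U\subseteq\Sigma$ be compact with positive volume, let $X$ be uniform on
      $U$, and let $y\in Q$. Then
      \[ \E\,\cross[X,X+y]\le\frac{\per(U)}{\tau\vol(U)}. \]
\item Let $X$ be uniform on $Q$, let $c\in\Sigma$, and let $\alpha\in(0,1)$. Then
      \[ \E\,\cross[c+\alpha X,c+X]\le\frac n\tau\ln\frac1\alpha. \]
\end{enumerate}
In both cases the segment is almost surely generic, in the sense of
Section~\ref{sec:notation}.
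\end{theorem}

The second bound shows where the logarithm comes from. If one spreads a
distribution from a single normal cone to all of $Q$ by dilation, each doubling of
the scale is charged $\Theta(n/\tau)$ steps. The first bound offers a way around
this, because it applies to \emph{any} set $U$, convex or not. It is enough to
reach a set whose perimeter is $O(n)$ times its volume, even if that volume is
exponentially small. Our second tool finds such a set. For a set $S$ of vertices,
write
\[
  U(S)=Q\cap\bigcup_{v\in S}N_v .
\]

\begin{theorem}[Neighborhoods of small perimeter, see Section~\ref{sec:growth}]\label{thm:round}
Let $P$ be $(Q,\tau)$-wide and let $v$ be a vertex. There is an integer
$0\le k<2n/\tau$ such that the set $S$ of vertices within distance $k$ of $v$
satisfies $\per(U(S))\le2n\vol(U(S))$.
\end{theorem}

These two statements give the diameter bound directly.

\begin{theorem}\label{thm:diam}
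Any two vertices $v,w$ of a $(Q,\tau)$-wide polyhedron in $\R^n$ are at distance
less than $8n/\tau$.
\end{theorem}
\begin{proof}
Let $S$ and $T$ be the neighborhoods of $v$ and $w$ given by
Theorem~\ref{thm:round}. Choose $X$ and $Y$ independently and uniformly from
$U(S)$ and $U(T)$, and follow the objectives
\[
  X\ \longrightarrow\ X+Y\ \longrightarrow\ Y .
\]
Both $X$ and $Y$ lie in $Q$. Conditioning on $Y$, the first part of
Theorem~\ref{thm:cross} gives $\E\,\cross[X,X+Y]\le2n/\tau$. Conditioning on $X$
gives $\E\,\cross[Y,X+Y]\le2n/\tau$. Hence there is an outcome in which both
segments are generic and the two paths have total length at most $4n/\tau$.
Together they join a vertex of $S$ to a vertex of $T$. These two vertices are at
distance less than $2n/\tau$ from $v$ and from $w$, respectively.
\end{proof}

\paragraph{Related Work.}
Growing a neighborhood in the graph while tracking the volume of its normal cones
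is the method of Bonifas et al.~\cite{BDEHN}. They continue until two
neighborhoods must meet, whereas we stop as soon as the perimeter is small. This
stopping rule is in the spirit of region growing in graph partitioning~\cite{LR}.
Counting the crossings of a random segment by shifting mass towards the center of
each cone is due to Dadush and H\"ahnle~\cite{DH}, who built on work of Bonifas and
Dadush~\cite{BD}. Theorem~\ref{thm:cross} adapts their two intersection bounds
from the exponential distribution to uniform distributions on general sets.

For the \emph{circuit} diameter, a relaxation in which steps need not follow edges,
much weaker dependence on the conditioning is possible. It is logarithmic
in~\cite{DKNV}, and Natura~\cite{Nat} removed it altogether. Those results do not
bound the diameter of the graph.

\paragraph{Organization.}
Section~\ref{sec:notation} collects the facts we use about normal fans and volume.
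Sections~\ref{sec:intersection} and~\ref{sec:growth} prove the two ingredients of
the diameter bound. Section~\ref{sec:shadow} treats the shadow simplex path, and
Section~\ref{sec:lower} constructs the lower bounds. Corollary~\ref{cor:main} is
derived in Appendix~\ref{sec:additional}.

\section{Notation and definitions}\label{sec:notation}

We assume $n\ge2$, since otherwise the diameter is at most one. We use the
following standard facts about the normal fan (see, e.g.,~\cite{Sch,Zie}). The
cones $N_v$ are $n$-dimensional polyhedral cones with union $\Sigma$. Any two of
them meet in a common face. This face has dimension $n-1$ exactly when the two
vertices are adjacent, and we then call it a \emph{wall}. Let $Z$ be the union of
all faces of dimension at most $n-2$ of the cones $N_v$.

A segment $[c,d]\subseteq\Sigma$ is \emph{generic} if it avoids $Z$ and neither
endpoint lies in the linear span of a facet of a normal cone. Each endpoint of a
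generic segment lies in exactly one normal cone. The segment changes cones at
finitely many points, and each change crosses a wall. The number of these crossings
is $\cross[c,d]$. The corresponding vertices form a path of this length from the
maximizer of $c$ to the maximizer of $d$.

In Sections~\ref{sec:intersection}--\ref{sec:shadow}, $P$ is $(Q,\tau)$-wide.
Scaling $Q$ and all the points $u_v$ by a common factor, we may assume that
$\vol(Q)=1$. Since $Q$ is convex and contains $0$, we have $u_v\in N_v$, and
$\alpha Q\subseteq\beta Q$ for $0\le\alpha\le\beta$. The set $N_v\cap Q$ has
positive volume, because it contains $(u_v+\tau Q)/(1+\tau)$.

\subsection{The Brunn--Minkowski inequality}

For nonempty compact sets $U,V\subseteq\R^n$, the Brunn--Minkowski inequality
states that $\vol(U+V)^{1/n}\ge\vol(U)^{1/n}+\vol(V)^{1/n}$; see~\cite{Gar}.
Taking $V=\eps Q$ and letting $\eps\downarrow0$ gives
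\begin{equation}\label{eq:iso}
  \per(U)\ge n\vol(U)^{1-1/n}.
\end{equation}
Also $\per(Q)=n$, since $Q+\eps Q=(1+\eps)Q$.

\section{Intersection Bounds}\label{sec:intersection}

For $\eps>0$, call a point $z$ \emph{$\eps$-deep} if $z\in N_v+\eps u_v$ for some
vertex $v$. In that case
\begin{equation}\label{eq:deep}
  z+\eps\tau Q\subseteq N_v+\eps(u_v+\tau Q)\subseteq N_v .
\end{equation}
So a short step from a deep point crosses no wall. The next lemma shows that most
points are deep.

\begin{lemma}\label{lem:deep}
Let $U\subseteq\Sigma$ be compact. The points of $U$ that are not $\eps$-deep form
a set of volume at most $\vol(U+\eps Q)-\vol(U)$.
\end{lemma}
\begin{proof}
Consider the sets $(U\cap N_v)+\eps u_v$, one for each vertex $v$. Their volumes
sum to $\vol(U)$. The set belonging to $v$ lies in $N_v$, so any two of them
overlap in measure zero. All of them consist of $\eps$-deep points of $U+\eps Q$.
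Therefore the points of $U+\eps Q$ that are not $\eps$-deep have volume at most
$\vol(U+\eps Q)-\vol(U)$. The claim follows because $U\subseteq U+\eps Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Parametrize the segment as $z(s)$, $s\in[s_0,1]$. In part~1, let $z(s)=X+sy$ and
$s_0=0$, so that $z(s)$ is uniform on $U_s=U+sy$. In part~2, let $z(s)=c+sX$ and
$s_0=\alpha$, so that $z(s)$ is uniform on $U_s=c+sQ$. In both cases
$U_s\subseteq\Sigma$, and the velocity $z'(s)$ lies in $Q$.

The segment can meet a face $G$ of dimension at most $n-2$ only if $X$ lies in
$\linsp(G\cup\{y\})$ in part~1, or in $\linsp(G\cup\{c\})$ in part~2. These are
proper subspaces. Moreover, for each fixed $s$, the point $z(s)$ almost surely
avoids the spans of all facets. Hence the segment is almost surely generic.

For a positive integer $\ell$, put $s_j=s_0+j(1-s_0)/\ell$ and
$\eps=(1-s_0)/(\tau\ell)$. Let $D_\ell$ count the indices $0\le j<\ell$ for which
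$z(s_j)$ is not $\eps$-deep. The piece $[z(s_j),z(s_{j+1})]$ lies in
$z(s_j)+\eps\tau Q$. By~\eqref{eq:deep}, it stays in one cone if $z(s_j)$ is
$\eps$-deep. Almost surely, no subdivision point for any $\ell$ lies on a wall.
Then, for all large $\ell$, the crossings lie in the interiors of distinct pieces,
and so $\cross[z(s_0),z(1)]\le D_\ell$. By Fatou's lemma and Lemma~\ref{lem:deep},
\[
  \E\,\cross[z(s_0),z(1)]\le\liminf_{\ell\to\infty}\E D_\ell
  \le\liminf_{\ell\to\infty}\sum_{j=0}^{\ell-1}
     \frac{\vol(U_{s_j}+\eps Q)-\vol(U_{s_j})}{\vol(U_{s_j})}.
\]
In part~1, each of the $\ell=1/(\tau\eps)$ terms equals
$(\vol(U+\eps Q)-\vol(U))/\vol(U)$, so the right-hand side is at most
$\per(U)/(\tau\vol(U))$. In part~2, the $j$-th term is $(1+\eps/s_j)^n-1$, and the
sum converges to $\frac n\tau\int_\alpha^1\frac{ds}{s}=\frac n\tau\ln\frac1\alpha$.
\end{proof}

\section{Neighborhoods of small perimeter}\label{sec:growth}

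For a set $S$ of vertices, let $\partial S$ consist of the vertices in $S$ that
have a neighbor outside $S$. We first bound the perimeter of $U(S)$ in terms of the
volume of this outermost layer.

\begin{lemma}\label{lem:layer}
For every nonempty set $S$ of vertices,
\[
  \per(U(S))\le n\vol(U(S))+\frac n\tau\vol(U(\partial S)).
\]
\end{lemma}
\begin{proof}
Write $\Gamma=\bigcup_{v\in S}N_v$ and $U=U(S)=Q\cap\Gamma$. Let $\mathcal F$ be
the set of walls $F=N_v\cap N_w$ with $v\in S$ and $w\notin S$. For such a wall,
let $\nu_F$ be the unit normal pointing out of $N_v$, and put
$h_F=\max_{y\in Q}\pr{\nu_F}{y}$. We first show that
\begin{equation}\label{eq:per}
  \per(U)\le n\vol(U)+\sum_{F\in\mathcal F}h_F\vol_{n-1}(F\cap Q).
\end{equation}

Let $0<\eps\le1$ and $z=x+\eps y$ with $x\in U$ and $y\in Q$. The segment $[x,z]$
lies in $(1+\eps)Q\subseteq\Sigma$. There are three cases.

If $z\in\Gamma$, then $z\in(1+\eps)U$. This set has volume $(1+\eps)^n\vol(U)$.

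If $[x,z]$ meets $Z$, then $z\in(Z\cap2Q)+\eps Q$. This set has volume
$O(\eps^2)$, because $Z\cap 2Q$ is a bounded subset of finitely many subspaces of
codimension at least two.

Otherwise, let $x'\ne z$ be the last point of $[x,z]$ in $\Gamma$, say
$x'\in N_v$ with $v\in S$. Some cone $N_w$ with $w\notin S$ contains $x'$ and the
points just after it. As $x'\notin Z$, the common face $F=N_v\cap N_w$ is a wall in
$\mathcal F$, and $\pr{\nu_F}{y}\ge0$. It follows that
$0\le\pr{\nu_F}{z}\le\eps h_F$. Since $x'/(1+\eps)\in F\cap Q$, the orthogonal
projection of $z$ to $\linsp F$ is within distance $O(\eps)$ of the compact set
$F\cap Q$. The points $z$ with these two properties have volume at most
$\eps h_F(\vol_{n-1}(F\cap Q)+o(1))$.

Adding the three contributions proves~\eqref{eq:per}.

Now fix $v\in\partial S$ and a wall $F\in\mathcal F$ of $N_v$. From
$u_v+\tau Q\subseteq N_v$ we get $\tau h_F\le-\pr{\nu_F}{u_v}$, and the right-hand
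side is the distance from $u_v$ to $\linsp F$. So the pyramid
$\Pi_F=\conv(\{u_v\}\cup(F\cap Q))$ satisfies
\[
  h_F\vol_{n-1}(F\cap Q)\le\frac n\tau\vol(\Pi_F).
\]
These pyramids lie in $N_v\cap Q$. They have a common apex and their bases lie in
different facets of $N_v$, so their interiors are disjoint. Summing over $F$ and
then over $v\in\partial S$ bounds the sum in~\eqref{eq:per} by
$\frac n\tau\vol(U(\partial S))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Let $S_k$ be the set of vertices within distance $k$ of $v$. Put $U_k=U(S_k)$ and
$r_k=\vol(U_k)^{1/n}\in(0,1]$, with $S_{-1}=\emptyset$ and $r_{-1}=0$. Since
$\partial S_k\subseteq S_k\setminus S_{k-1}$, Lemma~\ref{lem:layer} gives
\[
  \per(U_k)-nr_k^n\le\frac n\tau\,(r_k^n-r_{k-1}^n)
  \le\frac{n^2}{\tau}\,r_k^{n-1}(r_k-r_{k-1}).
\]
Call $k$ \emph{bad} if $\per(U_k)>2nr_k^n$. For a bad $k$, the left-hand side
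exceeds $\frac12\per(U_k)$, which is at least $\frac n2r_k^{n-1}$
by~\eqref{eq:iso}. Hence
\[
  r_k-r_{k-1}>\frac{\tau}{2n}.
\]
If $k\ge1$ and all of $0,\dots,k-1$ are bad, then $1\ge r_{k-1}>k\tau/(2n)$. So
some index is not bad, and the first such index is less than $2n/\tau$.
\end{proof}

\section{The shadow simplex path}\label{sec:shadow}

\begin{proof}[Proof of Theorem~\ref{thm:shadow}]
Scaling an objective by a positive factor does not change its maximizer. The
segment $[u_v,X]$ therefore visits the same cones as the three consecutive segments
\[
  [u_v,\,u_v+\tau X],\qquad[u_v+\tau X,\,u_v+X],\qquad[u_v+X,\,X].
\]
The first lies in $N_v$ by Definition~\ref{def:wide}. By part~2 of
Theorem~\ref{thm:cross}, the second has at most $\frac n\tau\ln\frac1\tau$
crossings in expectation. By part~1 with $U=Q$ and $y=u_v$, the third has at most
$n/\tau$. The same bounds hold for $[X,u_w]$.
\end{proof}

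In the setting of Lemma~\ref{lem:tableau}, the body $Q$ and the points $u_v$ are
explicit. In particular, no basis of large determinant has to be found, as it does
in~\cite{BGK}. If $P$ is simple, each step of the path is one pivot of the shadow
simplex algorithm of~\cite{DH} and takes $O(mn)$ arithmetic operations. If $P$ is
degenerate and \emph{all} its feasible bases obey the tableau bound, the same
analysis applies to the symbolic perturbation of~\cite{DH}, whose feasible bases
are feasible for $P$. For rational $A$, the point $X$ can be sampled approximately
in polynomial time~\cite{DFK}. Membership in $Q$ is itself a linear program, so we
claim a short path here and not a faster algorithm for linear programming.

\section{Lower bounds}\label{sec:lower}

Item~1 of Theorem~\ref{thm:lower} comes from products. For $\tau>1/2$, take the
cube and $Q=[-1,1]^n$. For $\tau\le1/2$, take the product of $\lfloor n/2\rfloor$
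regular polygons with $N=\lfloor2/\tau\rfloor$ sides, times a segment if $n$ is
odd. Let $Q$ be the corresponding product of unit balls. Each polygon is
$\sin(\pi/N)$-wide, and $\sin(\pi/N)\ge2/N\ge\tau$. Diameters add under products,
which gives the claim.

The remaining items all come from one family. Fix integers $p,q,k\ge1$ with
$p+q=n-1$. Write points of $\R^{n-1}$ as $z=(s_1,\dots,s_p,t_1,\dots,t_q)$, and
set $z_0=0$. Let $\mathcal H$ be the arrangement of the hyperplanes $z_i-z_j=l$,
where $0\le i<j\le n-1$ and $l\in\Z$. Its cells form the standard triangulation of
$\R^{n-1}$, obtained by sorting the fractional parts of the coordinates. The only
integer points of a cell are its $n$ vertices. Its barycentric coordinates are the
gaps in the sorted list of $0$, $1$ and the fractional parts, so each has the form
$z_i-z_j-l$ with $l\in\Z$.

The polytope
\[
  R=\{z:\ 0\le s_1\le\dots\le s_p\le1,\quad
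          0\le t_1\le\dots\le t_q\le k,\quad t_q\le t_1+1\}
\]
is a union of cells. Let $\varphi(z)=\sum|z_i-z_j-l|$, summed over the hyperplanes
of $\mathcal H$ that meet $R$, and define
\[
  P_{p,q,k}=\{x\in\R^n:\ \pr{(1,z)}{x}\le\varphi(z)
            \text{ for all }z\in R\cap\Z^{n-1}\}.
\]

\begin{lemma}\label{lem:family}
The polyhedron $P_{p,q,k}$ is simple, and its feasible bases are the vertex sets
of the cells in $R$. It has tableau bound $k+1$ and diameter at least $pqk$.
\end{lemma}
\begin{proof}
For a cell $T\subseteq R$, let $z\mapsto\pr{(1,z)}{x_T}$ be the affine function
that agrees with $\varphi$ on $T$. It is at most $\varphi$ everywhere, with
equality exactly on $T$. So $x_T$ is a vertex whose tight rows are the $n$ vertices
of $T$. The normal cones of these vertices cover the cone over $\{1\}\times R$,
which is $\Sigma$. Hence there are no other vertices.

The tableau entries at $x_T$ are the values of the barycentric coordinates
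$z_i-z_j-l$ of $T$ at integer points of $R$. On $R$, the difference $z_i-z_j$
ranges over an interval of length at most $k+1$, and this interval contains $l$.
This gives the tableau bound.

Adjacent cells are separated by exactly one hyperplane of $\mathcal H$. The points
$(s,t)=(\mathbf1,\mathbf0)$ and $(\mathbf0,k\mathbf1)$ of $R$ are strictly
separated by the $pqk$ hyperplanes $t_j-s_i=l$ with $0\le l<k$. Cells containing
them are therefore at distance at least $pqk$.
\end{proof}

For the Euclidean statements we must choose an inner product. Write a vector of
$\R^n$ as $w=(w_0,s,t)$, and form its vector of increments
\[
  \sigma=(s_1,\ s_2-s_1,\dots,s_p-s_{p-1},\ t_2-t_1,\dots,t_q-t_{q-1})\in\R^{n-2}.
\]
Put $\sigma(I)=\sum_{i\in I}\sigma_i$ and $L=\lceil\log_2n\rceil$. Let $\mathcal D$
be the family of dyadic intervals $\{i2^h+1,\dots,(i+1)2^h\}$ contained in
$\{1,\dots,n-2\}$. Each index lies in at most $L$ members of $\mathcal D$, and each
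interval is a disjoint union of at most $2L$ members. Using this standard
decomposition, define the Euclidean norm
\[
  \|w\|^2=w_0^2+\frac{t_1^2}{k^2}+\sum_i\sigma_i^2
          +\frac1L\sum_{I\in\mathcal D}\sigma(I)^2 ,
\]
with dual norm $\|\cdot\|_*$. Applying a linear map to all rows turns $\|\cdot\|$
into the usual norm and changes the polyhedron only by a linear isomorphism. We may
therefore measure $\delta$ and $\tau$ in $\|\cdot\|$.

\begin{lemma}\label{lem:norms}
Suppose $k\ge L$. Every row $a$ of $P_{p,q,k}$ has $\|a\|\le\sqrt8$. If
$g_1,\dots,g_n$ is the dual basis of a feasible basis, then $\|g_i\|_*\le6k$ for
all $i$. If moreover $q=1$, then $\|g_i\|_*\le1$ for all but at most three
indices~$i$.
\end{lemma}
\begin{proof}
For a row we have $w_0=1$ and $0\le t_1\le k$, and $\sigma$ is a $0/1$ vector with
at most two ones. The four terms of $\|a\|^2$ are thus at most $1$, $1$, $2$
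and~$4$.

For every $w$ and every interval $J$, the Cauchy--Schwarz inequality gives
$|\sigma(J)|\le\sqrt{2L}\sqrt L\,\|w\|\le2L\|w\|$. A dual basis functional is a
homogenized barycentric coordinate $z_i-z_j-lw_0$ with $|l|\le k$. The difference
$z_i-z_j$ is a signed sum of at most one copy of $t_1$ and at most two interval
sums $\sigma(J)$. Its dual norm is at most $k+4L$, and so the functional has dual
norm at most $2k+4L\le6k$.

If $q=1$, exactly two barycentric coordinates of a cell involve $t_1$. The others
are among $\sigma_1,\dots,\sigma_p$ and $w_0-s_p$. Each $\sigma_i$ has dual norm at
most one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, items 2--6]
For items 3--5, choose $p$ and $q$ as equal as possible, so that $pq=\mu$. For
items 2 and~6, choose $p=n-2$ and $q=1$. In each case the diameter bound comes from
Lemma~\ref{lem:family}.

\emph{Item 3.} Take $k=1$. With the columns ordered as
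$s_1,\dots,s_p,w_0,t_q,\dots,t_1$, every row is a $0/1$ vector whose ones are
consecutive. Such a matrix is totally unimodular~\cite{Sch}. Up to a change of
coordinates, this is a dual transportation polyhedron as in~\cite{Bal}.

\emph{Item 4.} For $\kappa<3$, use item~3. Otherwise take
$k=\lfloor\kappa\rfloor-1\ge\kappa/3$.

\emph{Item 5.} Take $k=\lfloor1/(17\delta)\rfloor$, so that $k\ge L$ and
$k\ge1/(34\delta)$. In a feasible basis, the distance from $a_i$ to the span of the
other rows is $1/\|g_i\|_*$. By Lemma~\ref{lem:norms}, this is at least
$\|a_i\|/(6\sqrt8\,k)\ge\|a_i\|/(17k)\ge\delta\|a_i\|$.

\emph{Item 2.} Take $k=\lfloor1/(54\tau)\rfloor$, so that $k\ge n\ge L$ and
$k\ge1/(108\tau)$. For a feasible basis $a_1,\dots,a_n$, put
$u=\sum_i\|g_i\|_*a_i$. Then $g_i(u)=\|g_i\|_*$ for all $i$, so the normal cone
contains the ball of radius one around $u$. By Lemma~\ref{lem:norms},
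$\|u\|\le\sqrt8\,(n+18k)\le54k\le1/\tau$. Scaling by $1/\|u\|$ shows that the cone
is $\tau$-wide.

\emph{Item 6.} Take $k=\Delta$. The rows are the vectors $(1,s,t_1)$, where
$t_1\in\{0,\dots,k\}$ and $(1,s)$ ranges over a basis of the lattice $\Z^{n-1}$. A
nonsingular $n\times n$ submatrix uses each of these $n-1$ basis vectors, and
exactly one of them twice. Subtracting those two rows shows that its determinant is
$\pm(t_1-t_1')$, which is at most $k$ in absolute value.
\end{proof}

\appendix
\section{Additional proofs}\label{sec:additional}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The bound $8n^2\kappa$ follows from Theorem~\ref{thm:main} and
Lemma~\ref{lem:tableau}. It remains to estimate the tableau bound in each case.

\emph{Items 1 and 2.} By Cramer's rule, every entry of $AA_B^{-1}$ is, up to sign,
a determinant of $n$ rows of $A$ divided by $\det A_B$. For integral $A$ we have
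$|\det A_B|\ge1$, so we may take $\kappa=\Delta$.

\emph{Item 3.} Scale the inequalities so that all nonzero rows have unit length.
This changes neither $P$ nor $\delta$. The column $g_i$ of $A_B^{-1}$ that belongs
to $a_i$ has norm equal to the reciprocal of the distance from $a_i$ to the span of
the other rows of $B$. Hence $|\pr{a_j}{g_i}|\le1/\delta$ for all $j$, and we may
take $\kappa=1/\delta$.

\emph{Item 4.} Identify the affine space $\{x:Mx=h\}$ with $\R^{m-r}$, so that the
polyhedron is given by the inequalities $-x_j\le0$. Every vertex is the basic
solution for some set $C$ of $r$ independent columns of $M$. The inequalities
indexed by the complement $B$ of $C$ form a feasible basis in our sense. The
identity
\[
  x_C=M_C^{-1}h-M_C^{-1}M_Bx_B
\]
shows that its tableau entries are $0$, $1$ and the entries of $-M_C^{-1}M_B$. Each
column of the last matrix, extended by a single entry $1$ and by zeros, is a
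support-minimal vector of $\ker M$. So the tableau bound $\kappa_M$ holds, and the
diameter is at most $8(m-r)^2\kappa_M$.

Finally, we use the standard restriction to a common face. Two vertices with column
bases $C$ and $C'$ both lie on the face where all variables outside $C\cup C'$
vanish. This face is again in standard form, with rank $r$, at most $2r$ variables,
and circuit imbalance at most $\kappa_M$. Its edges are edges of the original
polyhedron. Hence the two vertices are at distance at most $8r^2\kappa_M$.
\end{proof}

\end{document}
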